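# The Effect of a Moving Pressure on Deep Water

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct steady three-dimensional wakes for the full capillary–gravity water-wave problem on infinite depth. A weak localized pressure travels at any speed between the minimal phase speed and the speed of the first second-harmonic resonance. We show that there is exactly one small solution satisfying the radiation condition. It decays like $r^{-1/2}$, and its phase differs from that of linear theory by a logarithmic term. The proof inverts the linearization, whose symbol vanishes along a curve, in Kondratiev spaces attached to the outgoing phase.

**Running head:** Nonlinear capillary–gravity wakes

## 1 Introduction

A jet of air drawn across a pond is accompanied by a stationary pattern of ripples. This paper shows that such patterns exist as solutions of the nonlinear equations of motion and determines their shape at large distances. Let an inviscid fluid fill the region $z<\eta(x)$, $x\in\mathbb R^2$, and let a pressure $\varepsilon P$ move over it with speed $c$ in the direction $x_1$. With density, gravity and surface tension scaled to one, steady potential flow in the moving frame is governed by

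$$
\begin{aligned}
&\Delta\phi=0\ \text{ in } z<\eta,\qquad \nabla\phi\to0\ \text{ as }|(x,z)|\to\infty,\\
&\phi_z=\nabla\eta\cdot\nabla_x\phi-c\,\eta_{x_1} &&\text{on } z=\eta,\\
&-c\,\phi_{x_1}+\tfrac12|\nabla\phi|^2+\eta-\operatorname{div}\frac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}}+\varepsilon P=0 &&\text{on } z=\eta.
\end{aligned}\tag{1.1}
$$

The linearization at $\eta=0$ is $L(D)\eta=-\varepsilon P$, with

$$L(k)=1+|k|^2-c^2k_1^2/|k|.$$

For $c^2<2$ the symbol is positive and no waves are radiated. For $c^2>2$ it vanishes on two closed curves, and a wake forms.

Three features make this second regime worth studying. First, it is the simplest three-dimensional instance of the nonlinear wave-resistance problem. Second, zero lies in the essential spectrum of $L(D)$, so the implicit function theorem does not apply in the usual spaces. Third, the wake decays only like $r^{-1/2}$. Cubic terms then shift the local wavenumber by an amount of order $1/r$, which is not integrable. The linear wake is therefore not a uniform approximation, however small $\varepsilon$ is.

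The linear theory goes back to Rayleigh [16]; see [9, 11] for accounts and [15] for the capillary–gravity wave resistance. Third-order interactions in ship waves were studied formally in [13], and nonlinear three-dimensional wakes were computed in [14]. Existence theorems are available for two-dimensional flows of finite depth [2, 12]. In three dimensions they cover situations without radiation, such as solitary waves with $c^2<2$ [3] and forced viscous waves [10]. We know of no existence theorem for a radiating solution of (1.1).

The closest results on radiation in nonlinear equations concern the Helmholtz equation. Gutiérrez [6] treats the cubic equation in dimensions three and four. Gell-Redman, Hassell, Shapiro and Zhang [4] treat degree $p$ in dimension $n$ when $(p-1)(n-1)/2>2$. For cubic terms in the plane this quantity equals one, the long-range threshold.

Our method comes from the work of Jaramillo, Scheel and Wu on impurities in one-dimensional stripes [8], extended to higher dimensions in [17]. They factor the symbol so that the linearization becomes a derivative. They invert it in Kondratiev spaces at the price of a loss of localization, and they treat the change of the far-field wavenumber separately from the localized remainder. Their critical set is a point, and we carry these steps over to a curve.

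Several other ideas are borrowed. Local reduction to an evolution equation is classical [1]. Regularity relative to an outgoing phase is used in [4]. The splitting into critical and slaved frequencies follows [3]. Combining a slowly growing weighted norm with an ordinary differential equation for the amplitude is the method of Hayashi and Naumkin [7] for the Schrödinger initial-value problem.

**Notation.** We write $\langle x\rangle=(1+|x|^2)^{1/2}$, $D=-i\nabla$ and $\hat u(k)=\int e^{-ik\cdot x}u\,dx$. The *spectrum* of a function is the support of its Fourier transform. The norm of $L^p_a$ is $\|\langle x\rangle^au\|_{L^p}$. Fix $\alpha\in(0,1)$. We let $[u]_j(x)$ be the $C^{j,\alpha}$-norm of $u$ on the unit disc centered at $x$, or on that disc times $[-1,0]$ if $u$ also depends on $z$. The norm of $C^{j,\alpha}_a$ is $\|[u]_j\|_{L^\infty_a}$. Constants may depend on $c$, $P$ and $\alpha$.

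**Outline.** Section 2 states the result. Section 3 constructs the outgoing inverse of $L(D)$, and Section 4 solves the nonlinear problem. Section 5 discusses the scope of the method. Two auxiliary estimates are proved in the appendix.

## 2 Main Result

**Hypothesis 2.1 (Localization of the pressure).** *The function $P$ is real and belongs to $C^{0,\alpha}_3$.*

**Hypothesis 2.2 (Speed).** *We have $2<c^2<3/\sqrt2$.*

The lower bound is the minimal phase speed. At the upper bound, a wave vector and its double are both zeros of $L$ for the first time. This is Wilton's resonance [18].

**Lemma 2.3 (Dispersion curve).** *The zero set of $L$ is $\Gamma\cup(-\Gamma)$, where $\Gamma$ is a smooth closed curve of positive curvature. On $\Gamma$, the vector $\nabla L$ is nonzero and points outward. Moreover, $\Gamma$ lies in a strip $k_-\le k_1\le k_+$ with $0<k_-<k_+<2k_-$.*

**Proof.** Put $\omega(\rho)=\sqrt{\rho+\rho^3}$, so that $|k|L=\omega(|k|)^2-c^2k_1^2$. Let $k_-<k_+$ be the roots of $\rho^2-c^2\rho+1$. Hypothesis 2.2 gives $1/\sqrt2<k_-<1<k_+<2k_-$.

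If $k\ne0$ and $\omega(|k|)\le ck_1$, then $k_-\le|k|\le k_+$, and hence $k_1\ge\omega(k_-)/c=k_-$. For $\rho>1/2$ we have $\omega'>0$ and $4\omega^3\omega''=3\rho^4+6\rho^2-1>0$. Thus $\omega(|k|)-ck_1$ has a positive definite Hessian on $k_1>1/2$. It is negative at $(1,0)$, so its zero set in this half-plane is a curve with the stated properties. ∎

For a unit vector $e$, let $k(e)\in\Gamma$ be the point with outer normal $e$, and let $K(e)$ be the curvature there. The *outgoing phase* is

$$S(x)=\max_{k\in\Gamma}k\cdot x,\qquad \nabla S(x)=k(x/|x|).$$

We modify $S$ in $|x|<1$ to make it smooth, and write $\nabla_S=\nabla-i\nabla S$.

Choose $d_-<k_-$ and $d_+>k_+$ with $d_+<2d_-$. Let $\chi,\tilde\chi\in C_c^\infty(\{d_-<k_1<d_+\})$ be real, with $\chi=1$ near $\Gamma$ and $\tilde\chi=1$ near $\operatorname{supp}\chi$. We fix $\delta=1/20$ and set

$$\|\eta\|_{\rm out}=\|\eta\|_{C^{2,\alpha}_{1/2}}+\|\nabla_S\,\chi(D)\eta\|_{L^2_{1/2-\delta}}.$$

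Finiteness of the second term is a Sommerfeld radiation condition. It places the short capillary waves ahead of the pressure and the longer gravity waves behind it.

**Theorem 1.** *Assume Hypotheses 2.1 and 2.2. There are $\varepsilon_0,\varepsilon_*,C>0$ such that, for $0<\varepsilon<\varepsilon_0$, problem (1.1) has a classical solution with*

$$\|\eta\|_{\rm out}\le C\varepsilon,\qquad |\nabla\phi|\le C\varepsilon\langle(x,z)\rangle^{-1/2}.$$

*Up to a constant in $\phi$, it is the only solution with $\|\eta\|_{\rm out}\le\varepsilon_*$. For $r\ge2$, uniformly in unit vectors $e$,*

$$\eta(re)=2r^{-1/2}\operatorname{Re}\Big[a(e)\exp i\big(rS(e)+\nu(e)|a(e)|^2\log r\big)\Big]+O(\varepsilon r^{-7/10}).\tag{2.1}$$

*The amplitude $a$ is continuous, and*

$$a(e)=-\varepsilon\,\frac{e^{i\pi/4}\,\hat P(k(e))}{\sqrt{2\pi K(e)}\,|\nabla L(k(e))|}+O(\varepsilon^2),\qquad \nu(e)=\frac{\Lambda(k(e))}{|\nabla L(k(e))|},\tag{2.2}$$

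*where $\Lambda$ is the real coefficient defined in (4.4).*

By its definition, $\Lambda(k)$ is the cubic coefficient in the Stokes expansion of periodic waves with wave vector $k$. The classical expansion [18], which our proofs do not use, gives

$$\Lambda(k)=\frac{|k|^2(8+|k|^2+2|k|^4)}{2(2|k|^2-1)}.$$

This is positive on $\Gamma$. The logarithm in (2.1) is thus present in every direction in which waves are radiated.

The theorem also justifies the linear formula for the wave resistance [15].

**Corollary 2.4.** *The horizontal force exerted on the fluid is*

$$\int\varepsilon P\,\eta_{x_1}\,dx=\frac{\varepsilon^2}{2\pi}\int_\Gamma\frac{k_1|\hat P(k)|^2}{|\nabla L(k)|}\,ds+O(\varepsilon^3).$$

**Proof.** Section 4.4 shows that $\eta=\varepsilon\eta_1+O(\varepsilon^2)$ in $C^1_b$, where $\eta_1=-(L(D)-i0\operatorname{sgn}D_1)^{-1}P$. For $P\in C_c^\infty$, apply Parseval's identity. The principal value contributes an odd integrand, and the delta measure gives the stated integral. Both sides of the resulting formula for $\int P\,\partial_{x_1}\eta_1$ are continuous in $P\in L^2_{3/2}$, by Proposition 3.1 below. ∎

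## 3 Inversion in weighted spaces near a curve of essential spectrum

This section uses only that $\Gamma$ is a closed curve of positive curvature with $\nabla L$ pointing outward, and that $L$ is smooth and has no other zeros near $\operatorname{supp}\chi$. The model is the derivative $\partial_t:L^2_{\gamma-1}\to L^2_\gamma$, whose critical weight is $\gamma=1/2$; see [8]. We work slightly below that weight. This admits sources of size $r^{-3/2}$ and lets the amplitude grow slowly.

### 3.1 Kondratiev spaces with an oscillating phase

Let $\mathcal M_\gamma$ be the space with norm

$$\|F\|_{\mathcal M_\gamma}=\|F\|_{L^2_\gamma}+\|\nabla_SF\|_{L^2_{\gamma+1}}.$$

It is $e^{iS}$ times the Kondratiev space $M^{1,2}_\gamma$, so $C_c^\infty$ is dense in it. The *amplitude* of a function $v$ along the ray in direction $e$ is

$$b(t,e)=t^{1/2}e^{-itS(e)}v(te),\qquad t\ge1.$$

**Proposition 3.1 (Outgoing inverse).** *Let $0<\sigma<1/4$ and $\gamma=1/2-\sigma$. The operator $\chi(D)(L(D)-i0)^{-1}$ extends from $C_c^\infty$ to a bounded operator $\mathcal R:\mathcal M_\gamma\to\mathcal M_{\gamma-1}$. Write $v=\mathcal RF$ and $\|F\|=\|F\|_{\mathcal M_\gamma}$.*

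*(i) The function $v$ is the only solution of $L(D)v=\chi(D)F$ in $\mathcal M_{\gamma-1}$ with spectrum in $\operatorname{supp}\chi$.*

*(ii) We have $|v|\le C\langle x\rangle^{-1/2+\sigma}\|F\|$ and $|\nabla_Sv|\le C\langle x\rangle^{-1+\sigma}\|F\|$.*

*(iii) There is a bounded family $q_e\in C_c^\infty$, supported in $\{\chi=1\}$, with $q_e(k(e))=|\nabla L(k(e))|^{-1}$, such that for $1\le t_1\le t_2\le2t_1$,*

$$b(t_2,e)-b(t_1,e)=i\int_{t_1}^{t_2}t^{1/2}e^{-itS(e)}\,(q_e(D)F)(te)\,dt+O\big(t_1^{-1/4+\sigma}\|F\|\big).\tag{3.1}$$

*(iv) If $F=\tilde\chi(D)P$ with $P\in L^\infty_3$, then*

$$b(t,e)=\frac{e^{i\pi/4}\hat P(k(e))}{\sqrt{2\pi K(e)}\,|\nabla L(k(e))|}+O(t^{-1/4+\sigma}).$$

We prove this in the rest of the section. Since $\nabla S$ is homogeneous of degree zero outside the unit disc,

$$|\nabla S(x')-\nabla S(x)|\le C\min\{1,|x'-x|/\langle x\rangle\}.\tag{3.2}$$

Consequently, multipliers act almost pointwise on functions that oscillate like $e^{isS}$. We write $\nabla_{sS}=\nabla-is\nabla S$.

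**Lemma 3.2 (Multipliers).** *Let $m\in C_c^\infty$, $s\in\mathbb Z$, $a\in\mathbb R$ and $p\in\{2,\infty\}$. Then*

$$\|m(D)H-m(s\nabla S)H\|_{L^p_{a+1}}\le C\big(\|H\|_{L^p_a}+\|\nabla_{sS}H\|_{L^p_{a+1}}\big).\tag{3.3}$$

*Moreover, $m(D)$ is bounded from $\mathcal M_a$ into $\mathcal M_a\cap L^\infty_{a+1/2}$.*

**Proof.** At $x$, the difference in (3.3) equals

$$\int\check m(x')\big[H(x-x')-e^{-is\nabla S(x)\cdot x'}H(x)\big]dx'.$$

Differentiate $e^{is\tau\nabla S(x)\cdot x'}H(x-\tau x')$ in $\tau$ and use (3.2). The bracket is then bounded by

$$C\langle x'\rangle^2\int_0^1\big(|\nabla_{sS}H|+\langle\cdot\rangle^{-1}|H|\big)(x-\tau x')\,d\tau.$$

Since $\check m$ decays rapidly, Minkowski's inequality gives (3.3).

Applying (3.3) to $m(k)$ and $k\,m(k)$ bounds $\nabla_Sm(D)H$ in $L^2_{a+1}$. Finally, Ladyzhenskaya's inequality for $e^{-iS}H$ bounds the $L^4$-norm of $H$ on an annulus $\langle x\rangle\sim R$ by $CR^{-a-1/2}\|H\|_{\mathcal M_a}$. Convolution with $\check m$ turns this into the pointwise bound. ∎

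### 3.2 Normal form

Fix a unit vector $e$, and write $x=te+ye^\perp$ and $k=\zeta e+\xi e^\perp$. Near $k(e)$, the curve $\Gamma$ is a graph $\zeta=h(\xi)$ over an interval $I$ containing $\xi_e=k(e)\cdot e^\perp$. We have

$$h(\xi_e)=S(e),\qquad h'(\xi_e)=0,\qquad h''(\xi_e)=-K(e),$$

and we take $I$ so small that $|h'|\le1/2$ on it. In a disc $B_e\subset\{\chi=1\}$ centered at $k(e)$, the symbol factors as

$$L(k)=(\zeta-h(\xi))\,\ell(k),\qquad \ell>0\text{ smooth},\qquad \ell(k(e))=|\nabla L(k(e))|.\tag{3.4}$$

Shrinking $B_e$, choose $n\in C_c^\infty(I)$ equal to one on the $\xi$-projection of $B_e$. Extend $h$ to $\mathbb R$ with $h''<0$ everywhere and $h''$ constant outside a compact set. All these choices can be made uniformly in $e$.

For $t>0$ put $\xi(x)=(h')^{-1}(-y/t)$. Since the outer normal to the graph is $e-h'e^\perp$, the following hold for $|x|\ge1$:

$$
\begin{aligned}
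&t>0,\ \xi(x)\in I\ \Longrightarrow\ (\partial_tS,\partial_yS)=\big(h(\xi(x)),\xi(x)\big),\\
&\nabla S(x)\in B_e\ \Longrightarrow\ t>0,\ \ y+th'(\partial_yS)=0.
\end{aligned}\tag{3.5}
$$

The operator $J=y+th'(D_y)=e^{ith(D_y)}ye^{-ith(D_y)}$ commutes with $D_t-h(D_y)$. For functions of $y$ we write

$$\|u\|=\|u\|_{L^2(\mathbb R)},\qquad |u|_t=\|u\|+\|Ju\|.$$

The next lemma is proved in Section 6.1.

**Lemma 3.3.** *Let $u(y)$ have spectrum in $\{n=1\}$.*

*(a) For $G\in C_c^\infty(\mathbb R)$ and $\lambda\ge\max\{1,|t|\}$,*

$$\big\|G\big(\tfrac t\lambda h'(D_y)\big)u-G\big(-\tfrac y\lambda\big)u\big\|\le C_G\,\lambda^{-1}|u|_t.$$

*(b) For $t\ge1$, with $\kappa(e)=(2\pi K(e))^{-1/2}e^{-i\pi/4}$,*

$$u(0)=\kappa(e)\,t^{-1/2}\,\hat u(\xi_e)+O(t^{-3/4}|u|_t).$$

### 3.3 Proof of Proposition 3.1

By density it suffices to prove the estimates for $F\in C_c^\infty$. Write $\chi$ as a finite sum of a function vanishing near $\Gamma$ and functions $m\in C_c^\infty(B_e)$, for various $e$. The first summand, divided by $L$, is a smooth multiplier, and Lemma 3.2 gives the required bounds for it. We consider one of the others.

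**Reduction to a derivative.** Put $q=m/\ell$, $f=q(D)F$ and $v_m=m(D)(L(D)-i0)^{-1}F$. By (3.4),

$$(D_t-h(D_y))v_m=f,\qquad v_m(t)=i\int_{-\infty}^te^{i(t-t')h(D_y)}f(t')\,dt'.\tag{3.6}$$

We have $Jf=y\,q(D)F+t\,(h'q)(D)F$. Apply (3.3) to both multipliers. By the second line of (3.5), the leading terms cancel for $|x|\ge1$, and $q(\nabla S)=0$ there when $t<0$. Hence

$$\|f\|_{L^2_\gamma}+\|Jf\|_{L^2_\gamma}+\|1_{t<0}f\|_{L^2_{\gamma+1}}\le C\|F\|.\tag{3.7}$$

For $R\ge4$ define

$$Q(R)=\int_{|t|\le4R}|f(t)|_t\,dt+R\int_{t<-R/4}\|f(t)\|\,dt.$$

Use the Cauchy–Schwarz inequality on dyadic intervals in $t$, together with $\langle t\rangle\le\langle x\rangle$. By (3.7) there are $a_j\ge0$ with $\sum a_j^2\le C\|F\|^2$ and

$$R^{-\sigma}Q(R)\le\sum_{j\ge0}\min\big\{(2^j/R)^\sigma,(R/2^j)^{1-\sigma}\big\}\,a_j.$$

Young's inequality for sequences now gives

$$Q(R)\le CR^\sigma\|F\|,\qquad \sum_{R=4,8,\dots}R^{-2\sigma}Q(R)^2\le C\|F\|^2.\tag{3.8}$$

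For $|t|\le4R$ write $v_m=v^\sharp+v^\flat$, where $v^\sharp$ is the part of the integral (3.6) with $t'<-R/4$. Then

$$\|v^\sharp(t)\|\le Q(R)/R,\qquad |v^\flat(t)|_t\le Q(R),\qquad v^\flat(t)=0\ \text{ for }t\le-R/4.\tag{3.9}$$

**Estimates on annuli.** Let $\Omega_R=\{R/2\le|x|\le4R\}$, and let $\Omega_R(t)$ be its slice at fixed $t$. Put

$$Z=\big(h(D_y)-\partial_tS,\ D_y-\partial_yS\big),\qquad\text{so that}\qquad -i\nabla_Sv_m=Zv_m+(f,0).$$

We claim that, for $-R/4\le t\le4R$ and $u$ as in Lemma 3.3,

$$\|Zu\|_{L^2(\Omega_R(t))}\le CR^{-1}|u|_t.\tag{3.10}$$

Suppose first that $|t|\le R/4$. Then $R/4\le|y|\le4R$ on the slice. Apply Lemma 3.3(a) with $\lambda=R$ and with $G=1$ on $\pm[1/4,4]$, $G=0$ on $[-1/8,1/8]$. The first term in that lemma vanishes, so $\|u\|_{L^2(\Omega_R(t))}\le CR^{-1}|u|_t$. The same applies to $h(D_y)u$ and $D_yu$, whose $|\cdot|_t$-norms are at most $C|u|_t$.

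Suppose next that $t\ge R/4$. Take $\lambda=t$ and $G=(pn)\circ(h')^{-1}$, where $p(\xi)$ is $1$, $\xi$ or $h(\xi)$. This gives $p(D_y)u=(pn)(\xi(x))u+O(R^{-1}|u|_t)$ in $L^2$. The leading terms of $Zu$ cancel by the first line of (3.5). This proves (3.10).

From (3.9) and (3.10) we obtain

$$\|v_m(t)\|+R\,\|Zv_m(t)\|_{L^2(\Omega_R(t))}\le CQ(R),\qquad |t|\le4R,\tag{3.11}$$

and the same bound for $\partial_yv_m$. Square, integrate in $t$, multiply by $R^{-1-2\sigma}$ and sum over dyadic $R$. By (3.7) and (3.8), $\|v_m\|_{\mathcal M_{\gamma-1}}\le C\|F\|$. The disc $|x|\le4$ is covered by (3.9) with $R=4$.

If $R\le|x|\le2R$, the $y$-interval of length $R$ centered at $x$ lies in $\Omega_R$. On this interval, apply the one-dimensional Sobolev inequality to $Zv_m$ and the Gagliardo–Nirenberg inequality to $e^{-iS}v_m$. By (3.11) and $|\nabla^2S|\le C/R$,

$$|Zv_m(x)|\le CQ(R)/R,\qquad |v_m(x)|\le CQ(R)/R^{1/2}.$$

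Also $|f|\le C\langle x\rangle^{-1+\sigma}\|F\|$ by Lemma 3.2. This proves (ii).

**The amplitude along a ray.** Now let $e$ be the direction of the ray. Take $m\in C_c^\infty(B_e)$ equal to one near $k(e)$, and set $q_e=m/\ell$. For $t_1\le4$, formula (3.1) follows from (ii) and Lemma 3.2. Otherwise put $R=t_1$.

Since $v_m=m(D)v$, part (ii) and (3.3) with $p=\infty$ give $v-v_m=O(R^{-1+\sigma}\|F\|)$ at $te$ for $R\le t\le2R$. The function $v^\sharp$ obeys the same pointwise bound, because its $y$-spectrum is compact. Lemma 3.3(b) therefore gives

$$b(t,e)=\kappa(e)\,e^{-itS(e)}\,\widehat{v^\flat}(t,\xi_e)+O(R^{-1/4+\sigma}\|F\|).\tag{3.12}$$

The $t$-derivative of the main term is $i\kappa(e)e^{-itS(e)}\hat f(t,\xi_e)$. By Lemma 3.3(b) again,

$$\kappa(e)\hat f(t,\xi_e)=t^{1/2}f(te)+O(t^{-1/4}|f(t)|_t).$$

Integration in $t$ and (3.8) yield (iii).

In case (iv) we have $f\in L^\infty_3$. The main term of (3.12) is then $i\kappa(e)q_e(k(e))\hat P(k(e))+O(1/R)$, as claimed.

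**Uniqueness.** Let $v\in\mathcal M_{\gamma-1}$ have spectrum in $\operatorname{supp}\chi$ and satisfy $L(D)v=0$. Its spectrum then lies in $\Gamma$. For $m\in C_c^\infty(B_e)$, the function $u=m(D)v$ solves $(D_t-h(D_y))u=0$. By (3.3) and (3.5), $1_{t<0}u\in L^2_\gamma\subset L^2$. Since $\|u(t)\|$ is constant in $t$, we get $u=0$. Hence $v=0$. ∎

## 4 Wakes

We first eliminate the potential and the noncritical frequencies. This leaves an equation $L(D)v=\chi(D)\mathcal F(v)$ for the critical part of $\eta$. The inverse $\mathcal R$ loses a factor $r^\sigma$ against the decay rate $r^{-1/2}$, so direct iteration would not close. We therefore cut off the amplitude and solve the modified equation by contraction. We then use (3.1) to show that the cut-off is inactive.

### 4.1 Reduction to the critical frequencies

Let $\mathcal Kw=\langle\cdot\rangle^{-3}*w$ on $\mathbb R^2$. It is bounded on $L^\infty_a$ for $-1<a\le3$, uniformly for $0\le a\le3$. Schur's test with the function $\langle x\rangle^{-1}$ then shows that it is bounded on $L^2_a$ for $|a|<2$.

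We call a linear operator $\mathcal T$ *admissible* if it commutes with translations in $x$ and satisfies $[\mathcal Tu]_{j'}\le C\mathcal K[u]_j$ for the relevant $j,j'$. Derivatives, the trace at $z=0$ and multipliers in $C_c^\infty$ are admissible.

We need two further examples. Let $G$ be a vector field on $z\le0$ that vanishes for $z\le-1/2$. Define $\Pi G=\nabla\psi$, where $\Delta\psi=\operatorname{div}G$, $\psi_z=G_3$ at $z=0$, and $\nabla\psi\to0$ as $z\to-\infty$. Define also

$$T=\frac{1-\chi(D)-\chi(-D)}{L(D)}.$$

Section 6.2 shows that $\Pi:C^{0,\alpha}\to C^{0,\alpha}$ and $T:C^{0,\alpha}\to C^{2,\alpha}$ are admissible.

**Eliminating the potential.** Choose a smooth $\beta$ with $\beta=1$ near $z=0$ and $\beta=0$ for $z\le-1/2$. For small $\eta$, the map $\Psi(x,z)=(x,z+\beta(z)\eta(x))$ sends the lower half-space onto the fluid domain. Put

$$A=(\det\Psi')\,\Psi'^{-1}\Psi'^{-T},\qquad W=\nabla(\phi\circ\Psi),\qquad e_1=(1,0,0).$$

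The first two lines of (1.1) say that $A(W-ce_1)$ is divergence free and tangent to $z=0$. This is equivalent to

$$W=-\Pi\big[(A-I)(W-ce_1)\big].\tag{4.1}$$

Indeed, for a solution of (1.1), the difference of the two sides is a bounded harmonic gradient with zero Neumann data that vanishes at depth. It is zero by reflection and Liouville's theorem.

For small $\eta\in C^{2,\alpha}_0$, equation (4.1) has a unique solution $W\in C^{0,\alpha}_0$, analytic in $\eta$. The last line of (1.1) becomes

$$\eta-\operatorname{div}\frac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}}+\tfrac12\big[(W-ce_1)\cdot A(W-ce_1)-c^2\big]_{z=0}+\varepsilon P=0.$$

We write this as

$$L(D)\eta=g,\qquad g=-\varepsilon P-N(\eta),\qquad N(\eta)=O(\eta^2).\tag{4.2}$$

**Eliminating the noncritical frequencies.** Given small $u$ and $p$, consider

$$\eta=u+Tg,\qquad g=-p-N(\eta).\tag{4.3}$$

**Lemma 4.1.** *For small $(u,p)\in C^{2,\alpha}_0\times C^{0,\alpha}_0$, equation (4.3) has a unique small solution. It satisfies $g(u,p)=-p+\sum_{i+j\ge2}g_{ij}$, where $g_{ij}$ is multilinear of degree $i$ in $u$ and $j$ in $p$. These forms have the following properties.*

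*(a) Each is a finite sum of compositions of pointwise products and admissible operators.*

*(b) If the arguments are measured with weights $a_l\ge0$ and $a=\sum a_l\le3$, the norm of $g_{ij}$ as a map into $C^{0,\alpha}_a$ is at most $C^{i+j}$.*

*(c) Each $g_{i0}$ is real and commutes with translations and with $x\mapsto-x$.*

**Proof.** Existence and uniqueness follow from the analytic implicit function theorem. The nonlinear terms in (4.1)–(4.3) are convergent power series in pointwise products, composed with admissible operators. Comparing homogeneous parts defines the forms recursively and gives (a).

Products add weights, and admissible operators preserve them. The constants are uniform as long as the total weight lies in $[0,3]$. Take the supremum of the norm of each form over all permitted weights. These suprema obey the same recursive inequalities as the unweighted norms. They are therefore majorized by the Taylor coefficients of a scalar analytic implicit function, which gives (b).

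Part (c) follows from the symmetry $(\eta(x),\phi(x,z))\mapsto(\eta(-x),-\phi(-x,z))$ and the evenness of the symbol of $T$. ∎

Let $k\in\Gamma$, $w_0\in\mathbb C$ and $u=w_0e^{ik\cdot x}+\text{c.c.}$ By translation invariance, $g_{40}(u)$ contains only even harmonics, and

$$g_{30}(u)=\Lambda(k)|w_0|^2w_0\,e^{ik\cdot x}+\text{c.c.}+\text{third harmonics}.\tag{4.4}$$

For real $w_0$, the function $g_{30}(u)$ is real and even. Hence **$\Lambda(k)$ is real**. It is continuous in $k$ by Lemma 4.2(a) below.

For complex-valued $w$, define

$$\mathcal F(w)=\tilde\chi(D)\,g\big(2\operatorname{Re}\tilde\chi(D)w,\ \varepsilon P\big).$$

Suppose that $v$ is small, has spectrum in $\operatorname{supp}\chi$, and solves

$$L(D)v=\chi(D)\mathcal F(v).\tag{4.5}$$

Then $\eta=v+\bar v+Tg$ solves (4.2). Moreover $\chi(D)\eta=v$, since (4.5) gives $(1-\chi(D))v=\chi(D)Tg$. Conversely, if $\eta$ is a small solution of (4.2), then $v=\chi(D)\eta$ solves (4.5) and $\eta=v+\bar v+Tg$.

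### 4.2 The reduced nonlinearity

Let $M(w_1,\dots,w_j)$, $j\in\{3,4\}$, be the form $g_{j0}$ with $\tilde\chi(\pm D)w_l$ in its $l$-th argument, possibly followed by a multiplier in $C_c^\infty$. By Lemma 4.1(a),

$$|M(w_1,\dots,w_j)|\le M^\sharp(|w_1|,\dots,|w_j|),$$

where $M^\sharp$ is a positive multilinear form built from finitely many products and copies of $\mathcal K$.

**Lemma 4.2.** *Let $a_l\ge0$ and $a=\sum a_l$.*

*(a) Let $a\le2$, $0\le\vartheta<1$ and $x\in\mathbb R^2$. If the arguments are $\langle\cdot\rangle^{-a_l}$, with one of them multiplied by $\langle\cdot-x\rangle^\vartheta$, then $M^\sharp(x)\le C\langle x\rangle^{-a}$.*

*(b) If $a<2$, then $M^\sharp$ is bounded into $L^2_a$ when one argument is measured in $L^2_{a_l}$ and the others in $L^\infty_{a_l}$.*

**Proof.** For (a), distribute the extra factor over the convolutions that connect its argument to $x$, using Peetre's inequality. Their kernels become $\langle\cdot\rangle^{-3+\vartheta}$, which still act boundedly on $L^\infty_{a'}$ for $0\le a'\le2$. Part (b) follows from the mapping properties of $\mathcal K$. ∎

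We use two norms:

$$\|w\|_\sigma=\|w\|_{\mathcal M_{-1/2-\sigma}}+\|w\|_{L^\infty_{1/2+\delta-\sigma}},\qquad \sigma\in\{\delta,2\delta\}.$$

The norm $\|\cdot\|_\delta$ contains the sharp decay rate. The weaker norm $\|\cdot\|_{2\delta}$ will measure differences, which grow because nearby solutions have different logarithmic phases.

**Lemma 4.3.** *Let $0\le\varepsilon\le\mu$ be small, and let $\|w\|_\delta,\|w'\|_\delta\le\mu$.*

*(i) For $\sigma\in\{\delta,2\delta\}$,*

$$\|\mathcal F(w)-\mathcal F(w')\|_{\mathcal M_{1/2-\sigma}\cap L^\infty_{3/2+\delta-\sigma}}\le C(\mu^2+\varepsilon)\|w-w'\|_\sigma.$$

*In the same spaces, $\mathcal F(0)+\varepsilon\tilde\chi(D)P=O(\varepsilon^2)$.*

*(ii) If also $|\nabla_Sw|\le\mu\langle x\rangle^{-1+\delta}$, then at $x=te$, $t\ge2$,*

$$q_e(D)\big(\mathcal F(w)+\varepsilon P\big)=\nu(e)|w|^2w+O\big((\mu^3+\varepsilon\mu)\,t^{-17/10}\big).$$

**Proof.** We sort the terms of $g$ by degree.

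*Terms containing $P$, and terms of degree at least five.* In a term containing $P$, assign the weight $3$ to one factor $P$ and the weight $0$ to all other factors. In the remaining terms, assign $1/2+\delta-\sigma$ to the factor $w-w'$ and $1/2$ to four others. By Lemma 4.1(b), the total contribution to the difference, and to its gradient, is

$$O\big((\varepsilon+\mu^4)\|w-w'\|_\sigma\big)\quad\text{in }L^\infty_{5/2+\delta-\sigma}\subset L^2_{3/2-\sigma}.$$

This suffices for (i). The same assignment proves the statement on $\mathcal F(0)$ and puts these terms into the error in (ii).

*Quadratic terms.* Admissible operators commute with convolutions and so do not enlarge spectra. Hence the spectrum of $g_{20}$ lies in

$$\{|k_1|<d_+-d_-\}\cup\{|k_1|>2d_-\}.$$

Since $d_+<2d_-$, we have $\tilde\chi(D)g_{20}=0$.

*Cubic and quartic terms in (i).* The difference is a sum of terms $\tilde\chi(D)H$ with $H=M(w_1,\dots,w_j)$. Up to conjugation, one argument is $w-w'$ and the others are $w$ or $w'$. Put $s_l=-1$ if $w_l$ is conjugated and $s_l=1$ otherwise, and let $s=\sum s_l$. Write $E=\mu^2\|w-w'\|_\sigma$. Lemma 4.2(a) gives

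$$H=O(E)\quad\text{in }L^\infty_{3/2+\delta-\sigma}\subset L^2_{1/2-\sigma}.$$

By translation invariance and multilinearity, for each fixed $x$,

$$\nabla_{sS}H(x)=\sum_lM\Big(\dots,\ \nabla_{s_lS}w_l+is_l\big(\nabla S-\nabla S(x)\big)w_l,\ \dots\Big)(x).$$

The terms with $\nabla_{s_lS}w_l$ are $O(E)$ in $L^2_{3/2-\sigma}$ by Lemma 4.2(b). When the derivative falls on $w-w'$, we use the weights $\frac12-\sigma,\frac12,\frac12$. Otherwise we use $\frac12-\delta,\frac12+\delta-\sigma,\frac12$. A fourth factor receives the weight $0$.

For the remaining terms, (3.2) gives $|\nabla S(x')-\nabla S(x)|\le C\langle x'-x\rangle^\vartheta\langle x\rangle^{-\vartheta}$. With $\vartheta=1-\delta/2$, Lemma 4.2(a) bounds them by $CE\langle x\rangle^{-5/2-\delta/2+\sigma}$. We conclude that

$$\|H\|_{L^2_{1/2-\sigma}}+\|\nabla_{sS}H\|_{L^2_{3/2-\sigma}}\le CE.$$

If $s=1$, Lemma 3.2 bounds $\tilde\chi(D)H$ in $\mathcal M_{1/2-\sigma}$. If $s\ne1$, then $\tilde\chi(s\nabla S)=0$ for $|x|\ge1$. In that case (3.3) bounds both $\tilde\chi(D)H$ and its gradient in $L^2_{3/2-\sigma}$. This proves (i).

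*Cubic and quartic terms in (ii).* Fix $x=te$, and compare $w$ with the plane wave $w^x(x')=w(x)e^{ik(e)\cdot(x'-x)}$. For $|x'-x|\le t^{1/2}/2$, integrate $(\nabla-ik(e))w=O(\mu t^{-1+\delta})$ along the segment from $x$ to $x'$. Elsewhere, use the decay of $w$. This gives

$$|w(x')-w^x(x')|\le C\mu\big(\langle x'\rangle^{-1/2}+t^{-1/2}\big)\min\{1,\langle x'-x\rangle t^{-1/2+\delta}\}.$$

Bound the minimum by the square root of its second entry, and replace $w$ by $w^x$ in one argument at a time. By Lemma 4.2(a) with $\vartheta=1/2$, the value at $x$ changes by $O(\mu^3t^{-7/4+\delta/2})$, which is $O(\mu^3t^{-17/10})$.

For the plane wave, $q_e(D)$ removes every harmonic except the first. By (4.4), what remains at $x$ is $\nu(e)|w(x)|^2w(x)$. ∎

### 4.3 Existence and uniqueness

**The truncated problem.** Let $0\le\theta\le1$ be smooth, equal to one on $[0,1]$ and zero on $[2,\infty)$. For small $\mu>0$ define

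$$\mathcal C(v)=\theta\big(\langle x\rangle^{1/2}|v|/\mu\big)\,v,\qquad \mathcal B=\big\{v:\ \|v\|_{\mathcal M_{-1/2-\delta}}+\|v\|_{L^\infty_{1/2-\delta}}\le\mu\big\}.$$

By weak lower semicontinuity, $\mathcal B$ is complete in the metric of $\|\cdot\|_{2\delta}$. We claim that, for $v,v'\in\mathcal B$ and with $C$ independent of $\mu$,

$$\|\mathcal C(v)\|_\delta\le C\mu,\qquad \|\mathcal C(v)-\mathcal C(v')\|_{2\delta}\le C\|v-v'\|_{2\delta}.\tag{4.6}$$

To see this, put $B=\langle x\rangle^{1/2}e^{-iS}v$. The norm of $v$ in $\mathcal M_{-1/2-\sigma}$ is equivalent to $\|B\|_{L^2_{-1-\sigma}}+\|\nabla B\|_{L^2_{-\sigma}}$. The map $\mathcal C$ replaces $B$ by $\theta(|B|/\mu)B$. This function of $B$ is bounded by $2\mu$, its first derivatives by $C$, and its second derivatives by $C/\mu$. The gradient of the difference is thus at most

$$C|\nabla(B-B')|+C\mu^{-1}|B-B'|\,|\nabla B|.$$

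Since $|B-B'|\le\langle x\rangle^\delta\|v-v'\|_{2\delta}$, the bounds (4.6) follow.

Now set $\mathcal G(v)=\mathcal R\,\mathcal F(\mathcal C(v))$. By Lemma 4.3(i) and (4.6),

$$\|\mathcal F(\mathcal C(v))\|_{\mathcal M_{1/2-\delta}}\le C(\varepsilon+\mu^3).\tag{4.7}$$

By Proposition 3.1, there are $\mu_0$ and $C_1$ such that $\mathcal G$ maps $\mathcal B$ into itself whenever $C_1\varepsilon\le\mu\le\mu_0$.

Next, sum (3.1) over dyadic intervals with $\sigma=2\delta<1/4$. The errors form a convergent series, and the integral up to $t$ is at most $Ct^\delta\|F\|_{L^\infty_{3/2-\delta}}$. Therefore

$$\|\mathcal RF\|_{2\delta}\le C\|F\|_{\mathcal M_{1/2-2\delta}\cap L^\infty_{3/2-\delta}}.$$

Together with Lemma 4.3(i) and (4.6), this shows that $\mathcal G$ has Lipschitz constant $C(\mu^2+\varepsilon)$. After decreasing $\mu_0$, it has a unique fixed point $v\in\mathcal B$.

**Removing the cut-off.** Take $\mu=C_2\varepsilon$, where $C_2\ge C_1$ is still to be chosen, and let $\varepsilon$ be so small that $\mu^3\le\varepsilon$. The constants in this paragraph do not depend on $C_2$.

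By (4.7) and Proposition 3.1(ii), $|v|\le C\varepsilon\langle x\rangle^{-1/2+\delta}$ and $|\nabla_Sv|\le C\varepsilon\langle x\rangle^{-1+\delta}$. Since $|\nabla_S\mathcal C(v)|\le C(|\nabla_Sv|+|v|/\langle x\rangle)$, Lemma 4.3(ii) applies to $w=\mathcal C(v)$, with $\mu$ replaced by $C\mu$. Insert it into (3.1) with $\sigma=\delta$, suppressing $e$. For $2\le t_1\le t\le2t_1$ we obtain

$$b(t)=b(t_1)+i\int_{t_1}^tV(t')\,b(t')\,dt'+E(t),\qquad |E|\le C\varepsilon t_1^{-1/5},$$

where $V(t)=\nu\,\theta^3|b(t)|^2/t$ and $\theta$ is evaluated as in $\mathcal C(v)(te)$. The function $V$ is **real**, and $|V|\le C\mu^2/t$.

The function $b-E$ solves $(b-E)'=iV(b-E)+iVE$. Variation of constants gives

$$b(t)=\exp\Big(i\int_{t_1}^tV\Big)\,b(t_1)+O(\varepsilon t_1^{-1/5}).\tag{4.8}$$

The exponential has modulus one, and the errors are summable over dyadic $t_1$. Hence $\langle x\rangle^{1/2}|v|\le C_3\varepsilon$ on $\mathbb R^2$.

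Choose $C_2\ge C_3$. Then $\mathcal C(v)=v$, so $v$ solves (4.5), and $\eta=v+\bar v+Tg$ solves (4.2). By Lemma 4.1(b),

$$\|\eta\|_{\rm out}\le C\varepsilon,\qquad \eta-v-\bar v=O(\varepsilon\langle x\rangle^{-1}).\tag{4.9}$$

The bound on $\nabla\phi$ follows from (4.1) and the kernel estimate in Section 6.2. Since $\eta\in C^{2,\alpha}$, Schauder theory shows that $\phi$ is a classical solution.

**Uniqueness.** Let $\eta$ be any solution with $\|\eta\|_{\rm out}\le\varepsilon_*$. For small $\varepsilon_*$, the function $v=\chi(D)\eta$ solves (4.5) and satisfies $\|v\|_\delta\le\mu_0$. By Lemma 4.3(i) and Proposition 3.1(i), $v=\mathcal R\mathcal F(v)$. Thus $v$ is the fixed point of $\mathcal G$ for $\mu=\mu_0$. It determines $\eta$ by Lemma 4.1, and $\eta$ determines $\nabla\phi$ by (4.1). The solution constructed above belongs to this class once $C\varepsilon_0\le\varepsilon_*$.

### 4.4 Far-field expansions

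We now have $\theta=1$ in (4.8). It follows that $|b(t)|=\rho+O(\varepsilon t^{-1/5})$ for some $\rho=\rho(e)\ge0$. Insert this into $V$. The function $e^{-i\nu\rho^2\log t}b(t)$ then changes by $O(\varepsilon t_1^{-1/5})$ on $[t_1,2t_1]$. It converges, uniformly in $e$, to a continuous limit $a(e)$ with $|a|=\rho$, and

$$b(t,e)=a(e)\,e^{i\nu(e)|a(e)|^2\log t}+O(\varepsilon t^{-1/5}).\tag{4.10}$$

With (4.9), this proves (2.1).

Let $v_1=-\mathcal R\tilde\chi(D)P$, and let $b_1$ be its amplitude. By Lemma 4.3(i),

$$\mathcal F(v)+\varepsilon\tilde\chi(D)P=O(\varepsilon^2)\quad\text{in }\mathcal M_{1/2-\delta}.$$

Hence $\eta=\varepsilon(2\operatorname{Re}v_1-TP)+O(\varepsilon^2)$ in $C^1_b$, as used in Corollary 2.4. Applying (3.1) and Lemma 4.3(ii) to $v-\varepsilon v_1$ gives

$$|b(t)-\varepsilon b_1(t)|\le C(\varepsilon^2+\varepsilon^3\log t).$$

Evaluate this at $t=\varepsilon^{-5}$, and use (4.10) and Proposition 3.1(iv). The result is (2.2), which completes the proof of Theorem 1. ∎

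## 5 Discussion

We have shown that the linear theory of capillary–gravity wakes gives the correct amplitude and wave resistance to leading order, but needs a logarithmic correction of the phase. The weights absorb this correction because they stay just below the critical value. Reflection symmetry makes the cubic coefficient real, and this restores the sharp decay.

The theorem covers the whole range of supercritical speeds free of three-wave resonances. In physical terms this range is narrow: it ends at about $1.03$ times the minimal phase speed. Beyond it, the second harmonic $2k(e)$ meets $\Gamma$ in certain directions. The quadratic term then no longer drops out of Lemma 4.3, and we expect it to radiate additional waves of order $r^{-1/2}$. Those speeds, and Kelvin's pure gravity wake with its caustics, are not treated here. The threshold $\varepsilon_0$ depends on $c$, and we make no claim near the ends of the interval.

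The argument is not tied to water waves. Consider the planar Kerr equation $(-\Delta-1)u=\lambda|u|^2u+\varepsilon P$ with real $\lambda$. Here $\Gamma$ is the unit circle, and one writes $u=v+Tg$ with $T=(1-\chi)/L$. There are no quadratic or quartic terms, and the cubic term is $\lambda|v|^2v$. The strip condition, which served only to remove other harmonics, is then unnecessary. Sections 3 and 4 give small outgoing solutions with $\nu=\lambda/2$.

It remains open whether the steady wake is the long-time limit of the flow started from rest.

## 6 Appendix

### 6.1 Proof of Lemma 3.3

(a) Put $X=\frac t\lambda h'(D_y)$ and $Y=-y/\lambda$, so that $X-Y=J/\lambda$. The operator $e^{i\tau Y}$ shifts frequencies by $\tau/\lambda$. Since $h'$ is Lipschitz and $|t|\le\lambda$, we have $\|[X,e^{i\tau Y}]\|\le C|\tau|/\lambda$. Therefore

$$\|e^{i\tau X}u-e^{i\tau Y}u\|\le\Big|\int_0^\tau\|(X-Y)e^{i\tau'Y}u\|\,d\tau'\Big|\le C\langle\tau\rangle^2\lambda^{-1}|u|_t.$$

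Integrate against $\hat G(\tau)/2\pi$.

(b) Write $\hat u=e^{ith}w$. Then $\|w\|_{H^1}\le C|u|_t$ and $2\pi u(0)=\int e^{ith}nw\,d\xi$. Replacing $w$ by $w(\xi_e)$ and applying stationary phase gives the main term, with error $O(t^{-3/2}|u|_t)$.

The remainder $w-w(\xi_e)$ is bounded by $|\xi-\xi_e|^{1/2}\|w'\|$. The interval $|\xi-\xi_e|\le t^{-1/2}$ therefore contributes $O(t^{-3/4}|u|_t)$. On its complement, integrate by parts using $|h'|\ge C^{-1}|\xi-\xi_e|$. The boundary terms are $O(t^{-3/4}|u|_t)$, and the integral is bounded by

$$\frac Ct\int_{|\xi-\xi_e|>t^{-1/2}}\Big(\frac{|w'|}{|\xi-\xi_e|}+\frac{\|w'\|}{|\xi-\xi_e|^{3/2}}\Big)d\xi\le Ct^{-3/4}|u|_t.\qquad∎$$

### 6.2 Admissibility of $\Pi$ and $T$

Extend $G_1,G_2$ evenly and $G_3$ oddly across $z=0$. Then $\Pi G=\nabla\operatorname{div}\Delta^{-1}G$ in $\mathbb R^3$. Off the diagonal, the kernel is $O(|X-X'|^{-3})$, where $X=(x,z)$, and its gradient is $O(|X-X'|^{-4})$.

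Split $G$ with a smooth cut-off into parts near and far from the vertical line through $x$. The far part is supported in a layer of bounded thickness, so it contributes at most $C\mathcal K[G]_0(x)$. For the near part, the even components are Hölder continuous, and interior Schauder estimates apply. The Newtonian potential of the odd component vanishes on $z=0$, so the Schauder estimate for the Dirichlet problem in a half-space applies [5, Chapter 4]. Thus $[\Pi G]_0\le C\mathcal K[G]_0$. If $G\in C^{0,\alpha}_{1/2}$, the same kernel bound gives $\Pi G=O(\langle X\rangle^{-1/2})$ in the whole half-space.

Away from $k=0$, the symbol of $T$ is smooth and of order $-2$. That part maps $C^{0,\alpha}$ to $C^{2,\alpha}$, and its kernel decays rapidly away from the origin. Near $k=0$,

$$|\partial^j_k(L^{-1}-1)|\le C_j|k|^{1-|j|}$$

for every multi-index $j$. After subtraction of a smooth cut-off function, the dyadic piece at $|k|\sim2^{-l}$ therefore has a kernel bounded, with its derivatives, by $C2^{-3l}\langle2^{-l}x\rangle^{-4}$. The sum over $l\ge0$ is $O(\langle x\rangle^{-3})$. Hence $[Tu]_2\le C\mathcal K[u]_0$. ∎
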